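\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{mainprop}[mainthm]{Proposition}
\newtheorem{maincorollary}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Met}{\operatorname{Met}_{\mathcal{C}}(M)}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sp}{\operatorname{Sp}(2d,\mathbb{R})}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
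\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Optimal curvature bounds for entropy]{The optimal curvature bounds for the topological entropy of geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the best upper bound for the topological entropy of a geodesic flow with sectional curvature between $a$ and $b$, in every dimension. If $b>0$, the bound is approached in every $C^1$ neighborhood of every metric with $a<K<b$. Paternain and Petean suggested that their entropy inequality is the best possible. We show that under its own hypotheses it is optimal for exactly $n-1$ non-trivial values of the Ricci bound. Both results come from a variational formula, valid for every open convex curvature condition satisfied by a round sphere.
\end{abstract}

\maketitle

\section{Introduction and Statement of the Results}

Let $M$ be a closed connected manifold of dimension $n\geq 2$, and let $g$ be a smooth Riemannian metric on $M$. The {\it topological entropy} $h(g)$ is the exponential growth rate of the number of orbit segments of the unit speed geodesic flow that can be distinguished at a small scale. We write $K$ for the sectional curvature and $\Ric$ for the Ricci curvature of unit vectors.

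Curvature controls Jacobi fields, so bounds on the curvature give bounds on the entropy. Estimates of this type for positively curved manifolds go back to Berger and Bott \cite{BeBo}. Manning \cite{Man2} proved that $|K|\leq 1$ implies $h(g)\leq n-1$, with equality for hyperbolic manifolds. Paeng \cite{Pae} obtained a bound in terms of the Ricci curvature and the injectivity radius. The best bound known to us that uses only curvature is due to Paternain and Petean \cite[Theorem B]{PP}: if $K\leq k$, where $k>0$, and $\Ric\geq r$, then
\begin{equation}\label{PP}
h(g)\leq \frac{n-1}{2}\sqrt{k}-\frac{r}{2\sqrt{k}}.
\end{equation}
They used it to restrict the topology of non-negatively curved Einstein manifolds. They also wrote that it ``is probably the best that one can obtain in terms of the $C^0$-norm of the curvature tensor''.

To decide which bound is the best, one needs examples of large entropy with controlled curvature. When the curvature is positive the standard examples give no information, since compact symmetric spaces have zero entropy. Contreras \cite{Con} produced positive entropy by $C^2$-small perturbations, without an estimate of its size. Alves, Dahinden, Meiwes and Merlin \cite{ADMM} produced arbitrarily large entropy by $C^0$-small perturbations, without control of the curvature.

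Here we determine the best bound. Let $a<b$ with $b>0$, and put $\alpha=\sqrt{\max\{-a,0\}}$. For $\mu>\alpha$ define
$$
\tau(\mu)=\int_\mu^{\infty}\frac{du}{u^2+a}+\int_{-\infty}^{\mu}\frac{du}{u^2+b},
\qquad
\Phi(\mu)=\frac12\log\frac{\mu^2+b}{\mu^2+a}-\mu\,\tau(\mu).
$$
Then $\Phi'=-\tau<0$, and $\Phi(\mu)\to-\infty$ as $\mu\to\infty$. We set
$$
\lambda(a,b)=\inf\{\mu>\alpha;\ \Phi(\mu)<0\}.
$$
Thus $\lambda(a,b)$ is the zero of $\Phi$ if there is one, and it is $\alpha$ otherwise. Our main result is the following.

\begin{mainthm}\label{pinching}
Let $a<b$ and $b>0$.
\begin{itemize}
\item[1.] If $g$ satisfies $a\leq K\leq b$, then $h(g)\leq (n-1)\lambda(a,b)$.
\item[2.] Every metric on $M$ with $a<K<b$ is the $C^1$ limit of smooth metrics $g_m$ with $a<K<b$ and $h(g_m)\to(n-1)\lambda(a,b)$.
\end{itemize}
\end{mainthm}

So the bound is always optimal on the sphere $S^n$. If $a<0<b$ it is optimal on every closed manifold, because a large multiple of any metric has $a<K<b$. The table compares the bounds for $h(g)/(n-1)$.
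$$
\begin{array}{c|c|c}
\text{curvature} & \text{bound from (\ref{PP})} & \text{optimal bound}\\ \hline
0\leq K\leq 1 & 0.5 & \approx 0.244\\
1/4\leq K\leq 1 & 0.375 & \approx 0.155\\
\delta\leq K\leq 1,\ \delta\to1 & (1-\delta)/2 & \sim(1-\delta)/(2\pi)\\
-1\leq K\leq 11 & \approx 1.809 & 1
\end{array}
$$

\begin{remark}
Letting $\mu\to1$ in $\Phi$, we see that $\lambda(-1,b)=1$ if and only if
$$
\frac12\log\frac{1+b}{4}\leq\frac{1}{\sqrt b}\Big(\frac\pi2+\arctan\frac1{\sqrt b}\Big),
$$
that is, $b\leq b_*\approx 11.18$. Hence Manning's inequality $h(g)\leq n-1$ holds whenever $-1\leq K\leq b_*$. On every closed manifold it fails if $b_*$ is replaced by a larger number. It also follows that for $a\leq b\leq 0$ the optimal bound is the classical one, $(n-1)\sqrt{-a}$.
\end{remark}

We can also decide when (\ref{PP}) is optimal under its own hypotheses. Normalize $k=1$ and write $r=n-1-2j$, so that (\ref{PP}) reads $h(g)\leq j$. The case $j=0$ is that of constant curvature one.

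\begin{mainthm}\label{ricci}
For a real number $j>0$, let $E(n,j)$ be the supremum of $h(g)$ over all closed $n$-manifolds with $K\leq 1$ and $\Ric\geq n-1-2j$. Then $E(n,j)=j$ if $j\in\{1,\ldots,n-1\}$, and $E(n,j)<j$ for all other $j$. In the first case the supremum is approached by metrics on $S^n$.
\end{mainthm}

Letting $b\to\infty$ in Theorem \ref{pinching} gives the next statement.

\begin{maincorollary}\label{lower}
Every metric with $K>a$ is the $C^1$ limit of smooth metrics with $K>a$ whose entropies tend to infinity. In particular, a lower bound for $K$ together with two-sided bounds for the diameter and the volume does not bound the entropy.
\end{maincorollary}

These results come from a general formula. Put $d=n-1$, and let $\Sym_d$ be the space of real symmetric $d\times d$ matrices. For a bounded measurable $S:[0,T]\to\Sym_d$, let $P_S\in\Sp$ be the map $(y(0),y'(0))\mapsto(y(T),y'(T))$ of the Jacobi equation
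\begin{equation}\label{jacobi}
y''+S(t)y=0.
\end{equation}
Every $P\in\Sp$ can be written as
\begin{equation}\label{cartan}
P=O_1\diag(\sigma,\sigma^{-1})O_2,\qquad \sigma=\diag(\sigma_1,\ldots,\sigma_d),\quad\sigma_i\geq1,
\end{equation}
with $O_1,O_2$ orthogonal and symplectic. So $\Delta(P):=\|\wedge^dP\|=\sigma_1\cdots\sigma_d$ is the largest factor by which $P$ expands the volume of a Lagrangian subspace. For a compact set $\cK\subset\Sym_d$ define
\begin{equation}\label{H}
H(\cK)=\lim_{T\to\infty}\frac1T\log\sup_{S:[0,T]\to\cK}\Delta(P_S).
\end{equation}
By submultiplicativity, the limit exists and equals the infimum over $T>0$. By approximation in $L^1$, the supremum does not change if $S$ is required to be a step function.

A {\it convex curvature condition} is an open, convex, $O(n)$-invariant set $\cC$ of algebraic curvature tensors on $\R^n=\R e_0\oplus\R^d$. We denote by $\Met$ the set of smooth metrics whose curvature tensor, in orthonormal frames, lies everywhere in $\cC$. Let $R_c$ be the tensor of constant curvature $c$. Let $J(R)=R(\cdot,e_0)e_0\in\Sym_d$ be the Jacobi operator of $R$, so that $J(R_c)=cI$. We put
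$$
H_{\cC}=\sup\{H(\cK);\ \cK\subset J(\cC)\text{ compact}\}\in[0,\infty].
$$

\begin{mainthm}\label{general}
Let $\cC$ be a convex curvature condition containing $R_c$ for some $c>0$, and let $g\in\Met$. Then $h(g)\leq H_{\cC}$, and there are metrics $g_m\in\Met$ converging to $g$ in the $C^1$ topology with $h(g_m)\to H_{\cC}$. They can be taken equal to $g$ outside any given neighborhood of any given closed geodesic.
\end{mainthm}

In particular, the supremum of the entropy on $\Met$ is the same for all $n$-manifolds for which this set is non-empty.

\begin{remark}
The hypothesis $R_c\in\cC$ with $c>0$ cannot be dropped. Under the condition $-1<K<0$ we have $H_\cC=n-1$. However, $h$ is then the volume entropy \cite{Man1}, which is $C^0$ continuous. So near a metric of curvature $-1/4$ it stays close to $(n-1)/2$.
\end{remark}

To obtain Theorems \ref{pinching} and \ref{ricci} we then study two linear problems.

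\begin{mainprop}\label{linear}
\
\begin{itemize}
\item[1.] If $a<b$ and $b>0$, then
$$H(\{S;\ aI\leq S\leq bI\})=H(\{sI;\ a\leq s\leq b\})=d\,\lambda(a,b).$$
\item[2.] Let $j>0$ and $\cK_j=\{S;\ S\leq I,\ \tr(I-S)\leq 2j\}$. Then $H(\cK_j)\leq j$, and equality implies $j\in\{1,\ldots,d\}$.
\end{itemize}
\end{mainprop}

Several ideas in the proofs come from earlier work. The use of a fast oscillation to turn the Lyapunov exponents of a periodic orbit into entropy is due to Newhouse \cite{New}. It was developed for $C^1$ diffeomorphisms by Catalan and Tahzibi \cite{CT} and by Buzzi, Crovisier and Fisher \cite{BCF}. Our horseshoe has the form of the anti-integrable limit of Aubry and Abramovici \cite{AA}. We change the curvature along a geodesic by a case of Gromov's local flexibility principle, see B\"ar and Hanke \cite{BH}. For $d=1$, item 1 of Proposition \ref{linear} is an instance of the well known worst-trajectory analysis of planar switched systems, see \cite{BaBo,AM}. The new point in that item is that non-commuting matrices give no faster growth. We prove all the versions of these ideas that we use.

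In Section 2 we realize Newton equations near a closed geodesic without leaving $\Met$. In Section 3 we construct the horseshoes and prove Theorem \ref{general}. In Section 4 we prove Proposition \ref{linear}, and then Theorems \ref{ricci} and \ref{pinching} and Corollary \ref{lower}.

\section{Newton equations and some perturbation results}

In this section and the next, $\cC$ is as in Theorem \ref{general}. Since $J$ is linear and onto, $J(\cC)$ is open. For $B\in\Sym_d$, let $\iota(B)$ be the curvature tensor with $J(\iota(B))=B$ whose components vanish unless exactly two of the indices are $0$.

A closed geodesic is {\it prime} if it is not an iterate of a shorter one. Let $\gamma$ be a prime closed geodesic of $g$, of length $L$. Choose a parallel orthonormal frame $e_0=\gamma',e_1,\ldots,e_d$ along $\gamma:\R\to M$. The Fermi map $F(t,x)=\exp_{\gamma(t)}(\sum x_ie_i(t))$ satisfies $F(t+L,x)=F(t,Qx)$ for some $Q\in O(d)$, which we call the {\it holonomy} of $\gamma$.

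\begin{definition}
A {\it model} along $\gamma$ consists of a step function $R^*:[0,L]\to\cC$ and a smooth compactly supported function $W:[0,L]\times\R^d\to\R$, such that all the tensors $R^*(t)+\iota(D_y^2W(t,y))$ lie in one compact subset of $\cC$. Its {\it Newton equation} is
\begin{equation}\label{newton}
y''=-J(R^*(t))\,y-\nabla_yW(t,y).
\end{equation}
Its {\it return map} $G:\R^{2d}\to\R^{2d}$ is $G(y(0),y'(0))=(Qy(L),Qy'(L))$.
\end{definition}

The principal result of this section says that every model appears, approximately and at a small scale, in a geodesic flow.

\begin{proposition}\label{realization}
Let $g\in\Met$, let $U$ be a neighborhood of a prime closed geodesic $\gamma$, and let $(R^*,W)$ be a model along $\gamma$. Let $Z\subset\R^{2d}$ be a closed ball and $\delta>0$. There are a metric $\tilde g\in\Met$ and a disk transverse to its geodesic flow, identified with a ball $Z'\supset Z$ of $\R^{2d}$, such that:
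\begin{itemize}
\item[1.] $\tilde g=g$ outside $U$, and $\tilde g$ is $\delta$-close to $g$ in the $C^1$ topology;
\item[2.] every point of $Z$ has a first return to $Z'$, along a geodesic contained in $U$, after a time in $(L-\delta,L+\delta)$;
\item[3.] the return time and the return map $\tilde G:Z\to Z'$ are continuous, and $|\tilde G-G|<\delta$ on $Z$.
\end{itemize}
If $W$ depends smoothly on a parameter in a compact ball, with supports in a fixed compact set, then $\tilde G$ can be taken jointly continuous in the point and the parameter.
\end{proposition}

\begin{proof}
We work in the coordinates $(t,x)$ given by $F$, in which $g$ is Euclidean up to $O(|x|^2)$. Let $R(t)\in\cC$ be its curvature tensor at $(t,0)$. In any coordinates, the curvature tensor of a metric has the form
\begin{equation}\label{curv}
\Rm(g)=\cL(\partial^2g)+\mathcal{Q}(g,\partial g),
\end{equation}
where $\cL$ is linear with constant coefficients, and $\mathcal Q$ is smooth in $g$ and quadratic in $\partial g$. We use two properties of $\cL$.

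First, $\cL$ sends the second derivatives of $-\langle Bx,x\rangle\,dt^2$ to $\iota(B)$. Second, for each algebraic curvature tensor $A$ there is a symmetric tensor $q_A(x)$ on $\R^n$, whose coefficients are quadratic forms in $x\in\R^d$, with $\cL(\partial^2q_A)=A$. To see this, take any metric with curvature $A$ at a point, and take its quadratic part there in Fermi coordinates along the geodesic tangent to $e_0$. By doing this for a basis, we can make $q_A$ linear in $A$.

Two branches of a prime closed geodesic are never tangent, so $\gamma$ has finitely many multiple points. Let $E\subset[0,L]$ be a finite set containing $0$, $L$, the discontinuities of $R^*$, and all times at which $\gamma$ passes through a multiple point. Let $\zeta:[0,L]\to[0,1]$ be smooth and zero near $E$. Put
$$
A(t)=\zeta(t)(R^*(t)-R(t)),\qquad S^\zeta(t)=J(R(t)+A(t)),
$$
and consider the equation
\begin{equation}\label{newton2}
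y''=-S^\zeta(t)\,y-\zeta(t)\nabla_yW(t,y).
\end{equation}
It agrees with (\ref{newton}) at the times when $\zeta=1$. Its right-hand side is Lipschitz in $y$ and bounded at $y=0$, with constants independent of $\zeta$. We fix $\zeta$ equal to one outside a set of such small measure that, by Gronwall's inequality, the return map of (\ref{newton2}) is $\delta/2$-close to $G$ on $Z$.

By compactness and local injectivity of $F$, there is $\rho_0>0$ such that $F$ maps the tube $[0,L]\times\{|x|<\rho_0\}$ into $U$, and no point of the tube with $t\in\operatorname{supp}\zeta$ has the same image as another point of the tube. A tensor with compact support in $\operatorname{supp}\zeta\times\{|x|<\rho_0\}$ is therefore the pull-back to the tube of a tensor on $M$ supported in $U$. We make two perturbations of this kind.

\vspace{0.2cm}
{\it Step 1: the curvature along $\gamma$.}
Fix a smooth $\chi_0:\R\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For small $\rho$ let $\chi(x)=\chi_0(\log|x|/\log\rho)$. Then $\chi=1$ for $|x|\leq\rho^2$, $\chi=0$ for $|x|\geq\rho$, and
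$$|x||\partial\chi|+|x|^2|\partial^2\chi|=O(1/|\log\rho|).$$
Define
$$
g_1=g+\chi(x)\,q_{A(t)}(x).
$$
The added term has $C^1$ norm $O(\rho)$. As $\rho\to0$, its second derivatives in $x$ are $\chi\,\partial^2q_{A(t)}+o(1)$, and its other second derivatives are $O(\rho)$. By (\ref{curv}), for $|x|\leq\rho$ we have
$$
\Rm(g_1)=(1-\chi\zeta)R(t)+\chi\zeta R^*(t)+o(1).
$$
By convexity, the main term stays in a compact subset of $\cC$ independent of $\rho$. The coordinate frame is orthonormal up to $o(1)$. So we can fix $\rho$ such that $g_1\in\Met$ and $g_1$ is $\delta/2$-close to $g$ in $C^1$. The metric $g_1$ is still Euclidean up to $O(|x|^2)$, and its curvature at $(t,0)$ is $R(t)+A(t)$. In particular,
$$
(g_1)_{00}=1-\langle S^\zeta(t)x,x\rangle+O(|x|^3).
$$

\vspace{0.2cm}
{\it Step 2: the potential.}
For small $\eps>0$ define
$$
\tilde g=g_1-2\eps^2\zeta(t)\,W(t,x/\eps)\,dt^2.
$$
The added term has $C^1$ norm $O(\eps)$ and is supported where $|x|=O(\eps)$. There (\ref{curv}) gives
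$$
\Rm(\tilde g)=(1-\zeta)R(t)+\zeta\,\big(R^*(t)+\iota(D^2_yW(t,x/\eps))\big)+O(\eps).
$$
Again the main term stays in a compact subset of $\cC$. For small $\eps$, it follows that $\tilde g\in\Met$ and that item 1 holds.

\vspace{0.2cm}
{\it Step 3: the return map.}
A geodesic of $\tilde g$, written as a graph $t\mapsto(t,x(t))$, satisfies
$$
\ddot x^i=-\Gamma^i_{kl}\dot x^k\dot x^l+\Gamma^0_{kl}\dot x^k\dot x^l\dot x^i,
$$
with summation over $0\leq k,l\leq d$ and $\dot x^0=1$. Where $|x|=O(\eps)$, the metric is Euclidean up to $O(\eps^2)$, its $x$-derivatives are $O(\eps)$, and its $t$-derivatives are $O(\eps^2)$. Thus all the Christoffel symbols are $O(\eps)$, and $\Gamma^i_{00}=-\frac12\partial_i\tilde g_{00}+O(\eps^2)$. In the variable $y=x/\eps$, the geodesic equation is therefore (\ref{newton2}) up to an error $O(\eps)$, uniformly for bounded $(y,y')$.

Let $Z'$ be a ball containing the $\delta$-neighborhood of $Z\cup G(Z)$ in its interior. Identify $(y,y')\in Z'$ with the unit vector at $(0,\eps y)$ in the direction $(1,\eps y')$. For small $\eps$, Gronwall's inequality shows that each geodesic starting in $Z$ reaches $t=L$, after a length $L+o(1)$, at a point of $Z'$ which is $\delta$-close to its image under $G$. This point and this length depend continuously on the initial data.

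The tangent vector of this geodesic stays $O(\eps)$-close to $\gamma'(t)$, and $\gamma'$ is an embedded circle in $TM$. So the orbit can meet the disk only for $t$ near $0$ or $L$. There $t$ is a local coordinate which increases along the orbit. Hence $t=L$ is the first return.

For a compact family of potentials, all the estimates are uniform, and we use the same $\zeta$, $\rho$ and $\eps$ for all the parameters.
\end{proof}

As a first application we create long closed geodesics.

\begin{lemma}\label{long}
Let $g\in\Met$, let $U$ be an open neighborhood of a closed geodesic, and let $L_0>0$. There is $g'\in\Met$, arbitrarily $C^1$-close to $g$ and equal to $g$ outside $U$, with a prime closed geodesic contained in $U$ of length greater than $L_0$.
\end{lemma}

\begin{proof}
We may assume that the given geodesic is prime, with length $L$ and holonomy $Q$. Take $v\in\mathbb{C}^d\setminus\{0\}$ with $Qv=e^{i\vartheta}v$. The numbers $\omega>0$ with $R_{\omega^2}\in\cC$ form a non-empty open interval. Hence, for a sufficiently large prime $N>2L_0/L$, one of them satisfies $\vartheta+\omega L=2\pi p/N$, where $p$ is an integer not divisible by $N$.

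Let $G_0$ be the linear return map of the model $(R_{\omega^2},0)$. The initial data $z_k$ of the solutions
$$
y_k(t)=\re\big(e^{2\pi ikp/N}e^{i\omega t}v\big),\qquad k\in\Z/N\Z,
$$
are $N$ distinct points, and $G_0(z_k)=z_{k+1}$. For $k\neq0$ the function $y_k-y_0$ is analytic and not identically zero. So there are $0<t_1<t_2<L$ and $r>0$ such that $|y_k-y_0|>3r$ on $[t_1,t_2]$ for all $k\neq0$. Take a smooth function $\chi$ with $\chi(y)=1$ for $|y|\leq r$ and $\chi(y)=0$ for $|y|\geq 2r$. For smooth $f:[0,L]\to\R^d$ supported in $[t_1,t_2]$, put
$$
W_f(t,y)=-\chi(y-y_0(t))\,\langle f(t),y\rangle.
$$
If $f$ is small, then $(R_{\omega^2},W_f)$ is a model. Denote its return map by $G_f$.

For small $f$, the solution starting at $z_0$ satisfies $y''=-\omega^2y+f$. Hence $G_f(z_0)=z_1+\ell(f)$ with $\ell$ linear. By variation of constants $\ell$ is onto $\R^{2d}$, since $\sin\omega t$ and $\cos\omega t$ are linearly independent on $[t_1,t_2]$. Restrict $f$ to a small closed ball $\mathcal B$ about $0$ in a $2d$-dimensional subspace on which $\ell$ is an isomorphism. The next $N-1$ passages of the solution avoid the support of $W_f$, so
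$$
G_f^N(z_0)-z_0=G_0^{N-1}\ell(f),\qquad f\in\mathcal B.
$$

Apply Proposition \ref{realization} to this family, with $Z$ large and $\delta<L/2$ small. The continuous map $f\mapsto\tilde G_f^N(z_0)-z_0$ is as close as we wish on $\mathcal B$ to a fixed linear isomorphism. By Brouwer's theorem it has a zero $f$. If $\mathcal B$ and $\delta$ are small, the points $\tilde G_f^k(z_0)$, $0\leq k<N$, are close to the points $z_k$, and so they are distinct. Thus the orbit of $z_0$ under the corresponding geodesic flow has least period at least $N(L-\delta)>L_0$.
\end{proof}

The last tool is a controllability statement, of the kind that underlies Franks' lemma for geodesic flows \cite{Con,LRR}.

\begin{lemma}\label{control}
For every compact set $\mathcal G\subset\Sp$ there is $T_0>0$ such that each element of $\mathcal G$ equals $P_S$ for some step function $S:[0,T_0]\to J(\cC)$.
\end{lemma}

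\begin{proof}
Choose distinct positive rationals $\omega_1,\ldots,\omega_d$ so close to $\sqrt c$ that $S_0=\diag(\omega_1^2,\ldots,\omega_d^2)\in J(\cC)$. The solutions of $y''+S_0y=0$ have components $y_k(t)=\re(z_ke^{i\omega_kt})$, where $z\in\mathbb C^d$ is a linear coordinate on the space of initial data. They have a common period $T_*$, so $P_{S_0}$ is the identity when taken over $[0,T_*]$.

Identify the Lie algebra of $\Sp$ with the space of quadratic Hamiltonians. The derivative of $S\mapsto P_S$ at $S_0$ sends a step function $B:[0,T_*]\to\Sym_d$ to the quadratic form
$$
z\mapsto\frac12\int_0^{T_*}\langle B(t)y(t),y(t)\rangle\,dt.
$$
The image is a finite dimensional subspace, hence closed. So it contains the form $y_k(t)y_l(t)$ for all $k,l,t$. For $k\neq l$ the four frequencies $\pm\omega_k\pm\omega_l$ are distinct, and for $k=l$ the frequencies are $0$ and $\pm2\omega_k$. Taking Fourier coefficients in $t$, we see that the image contains the real and imaginary parts of all $z_kz_l$ and $z_k\bar z_l$. These span all the quadratic forms.

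By the inverse function theorem, applied on a finite dimensional space of step functions, there is an open symmetric neighborhood $\mathcal V$ of the identity whose elements are all of the form $P_S$ with $S:[0,T_*]\to J(\cC)$ a step function. Since $\Sp$ is connected, the increasing open sets $\mathcal V^m$ cover it. Choose $m$ with $\mathcal G\subset\mathcal V^m$, and put $T_0=mT_*$.
\end{proof}

\section{Horseshoes of large entropy}

In this section we prove Theorem \ref{general}. Along most of a long closed geodesic we prescribe a curvature giving almost maximal growth. On a part of bounded length we place an oscillating potential, together with two linear corrections that align it with the expanding directions.

We use the Poincar\'e--Miranda theorem: a continuous map from a box in $\R^m$ to $\R^m$ has a zero if, for each $i$, its $i$-th component is negative on one of the two faces normal to the $i$-th axis and positive on the other.

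\begin{proof}[Proof of Theorem \ref{general}]
The Jacobi operators of $g$, in all orthonormal frames, form a compact set $\cK_g\subset J(\cC)$. In parallel frames, the derivative of the geodesic flow on the invariant complement of the flow direction is $P_S$, with $S$ taking values in $\cK_g$. So, for every invariant measure, the sum of the positive Lyapunov exponents is at most $H(\cK_g)$ almost everywhere. Ruelle's inequality \cite{Rue} bounds the metric entropy by the integral of this sum. By the variational principle,
\begin{equation}\label{ruelle}
h(g)\leq H(\cK_g).
\end{equation}
This holds for every metric, and it gives $h(g)\leq H_\cC$.

Now fix a compact set $\cK\subset J(\cC)$ and an open neighborhood $U$ of a closed geodesic. It is enough to find metrics in $\Met$, arbitrarily $C^1$-close to $g$ and equal to $g$ outside $U$, with entropy at least $H(\cK)$ minus an arbitrarily small error. Multiplying all metrics by $c$ divides the curvature by $c$, and divides both $h$ and $H$ by $\sqrt c$. So we may assume that $R_1\in\cC$.

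\vspace{0.2cm}
{\it Step 1: the potential.}
Fix a smooth function $\beta\geq0$ with compact support in $(0,\pi/4)$ and $\int\beta(t)\cos t\,dt=1$. Fix a smooth compactly supported function $\chi$ on $\R^d$ equal to one on the unit ball. For $\kappa>0$ and $r\geq1$ let
$$
W(t,y)=\kappa\,\chi(y/r)\,\beta(t)\cos t\,\sum_{i=1}^d\cos\Big(\frac{y_i}{\cos t}\Big)
$$
for $t\leq\pi/4$, and let $W=0$ for $t\geq\pi/4$. We have $\|D_y^2W\|\leq C\kappa$, with $C$ independent of $r$ and $\kappa$. Fix $\kappa\leq1/4$ so small that $R_1+\iota(B)\in\cC$ whenever $\|B\|\leq C\kappa$.

Consider a solution of $y''=-y-\nabla_yW$ on $[0,\pi/4]$ which stays in $|y|\leq r$. Write
$$
y=q(t)\cos t+p(t)\sin t,\qquad y'=-q(t)\sin t+p(t)\cos t.
$$
The equation becomes
$$
q_i'=-\kappa\beta(t)\sin t\,\sin\phi_i,\qquad p_i'=\kappa\beta(t)\cos t\,\sin\phi_i,\qquad \phi_i=q_i(t)+p_i(t)\tan t.
$$
From now on $(q,p)$ denotes the value at time $0$, and $(\hat q,\hat p)$ the value at time $\pi/4$. The state $(y,y')$ at time $\pi/4$ is $\Theta(\hat q,\hat p)$, where $\Theta$ is a fixed orthogonal symplectic map.

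Since $\sin t\leq\cos t$ on this interval, each of $q_i(t)$ and $p_i(t)$ moves by at most $\kappa$. Suppose that $|p_i|\leq\kappa/4$. Then $|\phi_i-q_i|\leq3\kappa<\pi/3$ at all times. If moreover $q_i\in2\pi\Z\pm\pi/2$, then $\pm\sin\phi_i\geq1/2$, and so $\pm(\hat p_i-p_i)\geq\kappa/2$. Thus, for $|p_i|\leq\kappa/4$,
\begin{equation}\label{kick}
|\hat q_i-q_i|\leq\kappa,\qquad\text{and}\qquad\pm\hat p_i\geq\kappa/4\ \text{ if }\ q_i\in2\pi\Z\pm\pi/2.
\end{equation}

\vspace{0.2cm}
{\it Step 2: the linear part.}
Let $T_0$ be given by Lemma \ref{control} for
$$\mathcal G=\{P\in\Sp;\ \|P\|\leq16\pi/\kappa\}.$$
Now that $T_0$ is fixed, we apply Lemma \ref{long}. After an arbitrarily $C^1$-small perturbation within $\Met$, supported in $U$, there is a prime closed geodesic $\gamma\subset U$ whose length $L$ is as large as we wish. Let $Q$ be its holonomy, and put $\hat Q=\diag(Q,Q)$ and $T=L-\pi/4-2T_0>0$.

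Since the limit in (\ref{H}) is an infimum, there is a step function $S:[0,T]\to\cK$ with $\Delta(P_S)\geq\frac12e^{TH(\cK)}$. Write $P_S$ as in (\ref{cartan}), and put
$$
N_i=\lceil\sigma_i\rceil,\qquad\Lambda_i=8\pi N_i/\kappa,\qquad\Lambda=\diag(\Lambda_1,\ldots,\Lambda_d),\qquad D=\Lambda\sigma^{-1}.
$$
The diagonal entries of $D$ lie in $[8\pi/\kappa,16\pi/\kappa]$. Let $\mathcal J(q,p)=(p,-q)$. The maps
$$
C_1=O_2^{-1}\mathcal J\,\Theta^{-1},\qquad C_2=\hat Q^{-1}\diag(D,D^{-1})\,O_1^{-1}
$$
belong to $\mathcal G$, and
$$
\hat Q\,C_2\,P_S\,C_1\,\Theta=\diag(\Lambda,\Lambda^{-1})\,\mathcal J.
$$
Choose step functions $S_1,S_2:[0,T_0]\to J(\cC)$ with $P_{S_1}=C_1$ and $P_{S_2}=C_2$. Define $R^*=R_1$ on $[0,\pi/4]$. On $(\pi/4,L]$, let $R^*$ be a step function with values in $\cC$ such that $J(R^*)$ is the concatenation of $S_1$, $S$ and $S_2$, in this order. Then $(R^*,W)$ is a model along $\gamma$ for every $r\geq1$.

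\vspace{0.2cm}
{\it Step 3: the horseshoe.}
For $m\in\Z^d$ with $0\leq m_i<N_i$, consider the box
$$
B_m=\{(q,p);\ |q_i-2\pi m_i|\leq\pi/2\text{ and }|p_i|\leq\kappa/4\text{ for all }i\}.
$$
These $N=N_1\cdots N_d$ boxes are pairwise disjoint, and $|q_i|\leq2\pi N_i-3\pi/2$ on all of them. Take $r$ so large that the solutions starting in the boxes stay in $|y|\leq r$ up to time $\pi/4$. On the boxes, the return map $G=(G^q,G^p)$ of the model is then
$$
G(q,p)=(\Lambda\hat p,\,-\Lambda^{-1}\hat q).
$$
Since $\Lambda_i\kappa/4=2\pi N_i$, the estimates (\ref{kick}) give
\begin{equation}\label{cross}
\begin{aligned}
|G^p_i|&<\kappa/4&&\text{on }B_m,\\
\pm G_i^q&>2\pi N_i-\pi&&\text{on the face }q_i=2\pi m_i\pm\pi/2\text{ of }B_m.
\end{aligned}
\end{equation}
These are finitely many strict inequalities on compact sets. Apply Proposition \ref{realization}, with $Z$ containing all the boxes, and with $\delta<1$ so small that the return map $\tilde G$ of the new metric $\tilde g\in\Met$ also satisfies (\ref{cross}).

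Let $(m^k)_{k\in\Z/l\Z}$ be any periodic sequence of indices. On the box $\prod_kB_{m^k}$, with coordinates $z^k=(q^k,p^k)$, consider the functions
$$
\tilde G_i^q(z^k)-q_i^{k+1}\qquad\text{and}\qquad p_i^{k+1}-\tilde G_i^p(z^k).
$$
By (\ref{cross}), the first has opposite signs on the two faces where $q_i^k$ is extremal. The second has opposite signs on the two faces where $p_i^{k+1}$ is extremal. By the Poincar\'e--Miranda theorem, all these functions have a common zero. It is a periodic orbit of $\tilde G$ with the prescribed itinerary.

Let $X$ be the compact set of points whose full $\tilde G$-orbit stays in the union of the boxes. The itinerary map from $X$ to the full shift on $N$ symbols is continuous. Its image contains every periodic sequence, so it is onto. Hence $\tilde G|X$ has entropy at least $\log N$. The geodesic flow on the union of the orbits through $X$ is a suspension of $\tilde G|X$, with roof function at most $L+1$. By Abramov's formula and the variational principle,
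$$
h(\tilde g)\geq\frac{\log N}{L+1}\geq\frac{\log\Delta(P_S)}{L+1}\geq\frac{(L-\pi/4-2T_0)H(\cK)-\log2}{L+1}.
$$
Since $T_0$ does not depend on $L$, the last expression tends to $H(\cK)$ as $L\to\infty$. For each choice of the lower bound on $L$, both perturbations are supported in $U$ and are as $C^1$-small as we wish. This proves the theorem.
\end{proof}

\section{Optimal growth of Jacobi fields}

Here we prove Proposition \ref{linear} and deduce the remaining results. We first describe a Lagrangian subspace by $d$ angles. Each angle behaves as in a scalar Jacobi equation.

Let $Y(t)$ be a $d\times d$ matrix solution of (\ref{jacobi}) such that the columns of $\binom{Y}{Y'}$ are a basis of a Lagrangian subspace. Put $X=Y+iY'$. Since $Y^TY'$ is symmetric, the matrix $X^*X=Y^TY+Y'^TY'$ is real and positive definite. So $V(t)=|\det X(t)|$ is the volume of this basis, and
$$
\Omega=X\bar X^{-1}=X(X^*X)^{-1}X^T
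$$
is symmetric and unitary. Its real and imaginary parts are commuting symmetric matrices. Hence it has a real orthonormal eigenbasis $v_1,\ldots,v_d$, with eigenvalues $e^{2i\theta_k}$, where $\theta_k\in\R/\pi\Z$. Put $s_k=\langle Sv_k,v_k\rangle$. All these objects depend on $t$, but we need no regularity of the eigenbasis.

\begin{lemma}\label{angles}
For every $C^1$ function $\psi$ on $\R/\pi\Z$, the functions $\log V$ and $\sum_k\psi(\theta_k)$ are absolutely continuous, and almost everywhere
\begin{align}
(\log V)'&=\sum_k(1-s_k)\sin\theta_k\cos\theta_k,\label{vol}\\
\Big(\sum_k\psi(\theta_k)\Big)'&=\sum_k\psi'(\theta_k)\big(-1+(1-s_k)\cos^2\theta_k\big).\label{ang}
\end{align}
\end{lemma}

\begin{proof}
We have $X'=-iX+i(I-S)Y$ and $Y=(X+\bar X)/2$. Hence $X'=AX$, where
$$
A=-iI+\frac i2(I-S)(I+\Omega^{-1}).
$$
The diagonal entries of $A$ in the basis $(v_k)$ are
$$
A_{kk}=(1-s_k)\sin\theta_k\cos\theta_k+i\big(-1+(1-s_k)\cos^2\theta_k\big).
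$$
Since $(\log V)'=\re\tr A$, we obtain (\ref{vol}). Next, $\Omega'=A\Omega-\Omega\bar A$, and so
$$(\tr\Omega^m)'=m\tr\big(\Omega^m(A-\bar A)\big),\qquad m\in\Z.$$
This is (\ref{ang}) for $\psi(\theta)=e^{2im\theta}$. The general case follows by integrating in $t$ and approximating $\psi$ in $C^1$ by trigonometric polynomials.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
{\it Item 1, upper bound.} Write $\lambda=\lambda(a,b)$ and fix $\mu>\lambda$, so that $\Phi(\mu)<0$. Let $s_*(u)=a$ for $u\geq\mu$, and $s_*(u)=b$ for $u<\mu$. The function
$$
w(u)=\frac{u-\mu}{u^2+s_*(u)}
$$
has a positive denominator and is continuous on $\R$. It satisfies $w(u)(s-s_*(u))\geq0$ for all $s\in[a,b]$. With $u=\tan\theta$, define
$$
f(\theta)=(1+u^2)w(u)-u=-\mu+(1-s_*(u))\,w(u).
$$
The second expression shows that $f$ extends continuously to $\R/\pi\Z$, with $f(\pi/2)=-\mu$. The first gives
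$$
\int_{-\pi/2}^{\pi/2}f\,d\theta=\lim_{r\to\infty}\int_{-r}^{r}w(u)\,du=\Phi(\mu)<0.
$$
For $s\in[a,b]$ we compute
\begin{align*}
(1-s)\sin\theta\cos\theta-f(\theta)(\sin^2\theta+s\cos^2\theta)&=u-w(u)(u^2+s)\\
&=\mu-w(u)(s-s_*(u))\leq\mu.
\end{align*}
By continuity, the left-hand side is also at most $\mu$ at $\theta=\pi/2$.

Choose a continuous function $f_1\geq0$ with integral $-\Phi(\mu)$, supported in a neighborhood of $\pi/2$ on which $\sin^2\theta+a\cos^2\theta>0$. The last inequality remains true with $f+f_1$ in place of $f$. Moreover $f+f_1$ has integral zero, so it is the derivative of a $C^1$ function $\psi$ on $\R/\pi\Z$.

If $aI\leq S(t)\leq bI$, then every $s_k$ lies in $[a,b]$. Lemma \ref{angles} gives
$$
\Big(\log V+\sum_k\psi(\theta_k)\Big)'\leq d\,\mu.
$$
This holds for every Lagrangian subspace. Hence $\log\Delta(P_S)\leq d\,\mu T+2d\max|\psi|$ for every such $S$ on $[0,T]$. Letting $T\to\infty$ and then $\mu\to\lambda$ proves the upper bound.

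\vspace{0.2cm}
{\it Item 1, lower bound.} It suffices to find $s(t)\in[a,b]$ such that $y''+sy=0$ has a scalar solution with exponential growth rate $\lambda$. Indeed, for $S=sI$ the matrix solution $Y=yI$ then has $V=(y^2+y'^2)^{d/2}$.

If $\lambda=\alpha$, take $s\equiv a$. Otherwise $\Phi(\lambda)=0$. Start from $(y,y')=(0,1)$, and recall that $u=y'/y$ satisfies $u'=-(u^2+s)$. Use $s=a$ while $u$ decreases from $+\infty$ to $\lambda$, and then use $s=b$ until $y$ vanishes again. This takes time $\tau(\lambda)$. On each of the two intervals $y'^2+sy^2$ is constant. So at the end
$$
|y'|=\sqrt{\frac{\lambda^2+b}{\lambda^2+a}}=e^{\lambda\tau(\lambda)}.
$$
Extending $s$ periodically gives the required solution.

\vspace{0.2cm}
{\it Item 2.} If $S(t)\in\cK_j$, then $1-s_k\geq0$ and $\sum_k(1-s_k)\leq2j$. By (\ref{vol}) we have $(\log V)'\leq j$. Thus $\Delta(P_S)\leq e^{jT}$ and $H(\cK_j)\leq j$.

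Suppose that $H(\cK_j)=j$. Since the limit in (\ref{H}) is an infimum, the supremum of $\Delta(P_S)$ over $S:[0,1]\to\cK_j$ equals $e^j$. This supremum is attained. Indeed, $\cK_j$ is compact and convex, so these functions form a weak-$*$ compact subset of $L^\infty$, and $S\mapsto P_S$ is continuous on it by the Arzel\`a--Ascoli theorem.

So there is a Lagrangian solution with $(\log V)'=j$ almost everywhere on $[0,1]$. By (\ref{vol}), for almost every $t$ we have $\sum_k(1-s_k)=2j$, and $s_k=1$ unless $\theta_k=\pi/4$. Then (\ref{ang}) becomes
$$
\Big(\sum_k\psi(\theta_k)\Big)'=-\sum_k\psi'(\theta_k)+j\,\psi'(\pi/4).
$$
In other words, the signed measures $\nu_t=\sum_k\delta_{\theta_k(t)}-j\,\delta_{\pi/4}$ on $\R/\pi\Z$ satisfy
$$
\frac{d}{dt}\int\psi\,d\nu_t=-\int\psi'\,d\nu_t.
$$
Taking $\psi=e^{2im\theta}$, we see that $\nu_t$ is the translate of $\nu_0$ by $-t$. Since $\nu_0$ has finite support, there is $t\in(0,1)$ with $\nu_t(\{\pi/4\})=0$. For this $t$, the number of indices $k$ with $\theta_k(t)=\pi/4$ equals $j$. Therefore $j\in\{1,\ldots,d\}$.
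\end{proof}

\begin{proof}[Proof of Theorem \ref{ricci}]
If $K\leq1$ and $\Ric\geq d-2j$, then all the Jacobi operators lie in $\cK_j$. By (\ref{ruelle}) and Proposition \ref{linear}, we have $E(n,j)\leq H(\cK_j)\leq j$. The last inequality is strict unless $j\in\{1,\ldots,d\}$.

Now let $j\in\{1,\ldots,d\}$, and let $\cC$ be the convex curvature condition given by $K<1$ and $\Ric>d-2j$. Fix $c\in(0,1)$ so close to $1$ that $R_c\in\cC$. Let $R$ be the tensor whose curvature operator is diagonal in the basis $(e_k\wedge e_l)$, with eigenvalue $-1$ on $e_0\wedge e_1,\ldots,e_0\wedge e_j$ and eigenvalue $1$ on the other basis vectors. It has $K\leq1$. Its Ricci tensor is diagonal, with entries among $d-2j$, $d-2$ and $d$. Hence $(1-\eps)R+\eps R_c\in\cC$ for $0<\eps<1$.

The Jacobi operator of this tensor has the eigenvalue $-(1-\eps-\eps c)$ with multiplicity $j$. Taking $S$ constant and equal to this operator, we obtain $H_\cC\geq j\sqrt{1-\eps-\eps c}$ for small $\eps$. So $H_\cC\geq j$. Theorem \ref{general}, applied to the round sphere of curvature $c$, gives metrics on $S^n$ satisfying $\cC$ whose entropies tend to $j$.
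\end{proof}

It remains to prove the main theorem and its corollary.

\begin{proof}[Proof of Theorem \ref{pinching} and Corollary \ref{lower}]
If $a\leq K\leq b$, every Jacobi operator satisfies $aI\leq S\leq bI$. So item 1 of the theorem follows from (\ref{ruelle}) and Proposition \ref{linear}.

For item 2, let $\cC$ be the convex curvature condition $a<K<b$. It contains $R_s$ for all $s\in(a,b)$, and in particular for some $s>0$. By Proposition \ref{linear},
$$
H_\cC\geq d\,\lambda(a',b')\qquad\text{whenever }a<a'<b'<b\text{ and }b'>0.
$$
The function $\lambda$ is lower semicontinuous. Indeed, $\alpha$ is continuous in $a$, and if $\alpha<\mu<\lambda(a,b)$, then the inequality $\Phi(\mu)>0$ persists for $(a',b')$ near $(a,b)$. It follows that $H_\cC\geq d\,\lambda(a,b)$, and Proposition \ref{linear} gives the opposite inequality. By the Lyusternik--Fet theorem every closed Riemannian manifold has a closed geodesic. Thus Theorem \ref{general} gives item 2.

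Finally, for fixed $a$ and $\mu>\alpha$ we have $\Phi(\mu)\to\infty$ as $b\to\infty$. Hence $\lambda(a,b)\to\infty$. A metric with $K>a$ satisfies $a<K<b$ for all large $b$, so the first assertion of Corollary \ref{lower} follows from item 2. The second follows because the diameter and the volume are continuous in the $C^0$ topology.
\end{proof}

\end{document}
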